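\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bdry}{\partial}
\newcommand{\maps}{\colon\thinspace}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main_theorem}{\ref{main_thm}. Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title{Virtual fibering of 1-cusped hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every hyperbolic knot complement in $S^3$ is finitely
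  covered by the complement of a fibered knot in a closed 3-manifold.
  In fact, a 1-cusped hyperbolic 3-manifold has such a cover if and
  only if its longitude has odd order in homology.
\end{abstract}

\maketitle

\section{Introduction}

Thurston's Virtual Fibration Conjecture is now a theorem
\cite{Agol08, Agol13, Wise}: every finite volume hyperbolic 3-manifold
has a finite cover which fibers over $S^1$. The proof gives no control
on the number of cusps of this cover, and going to a further cover
never lowers that number. So a hyperbolic knot complement is covered
by the complement of a fibered \emph{link}, but it isn't clear that a
knot will do.

Earlier work points the other way. Calegari and Dunfield \cite{CD}
asked which knot complements in rational homology spheres are
commensurable with fibered ones. They found many knots, including the
non-fibered 2-bridge knots $K(p,q)$ with $p<40$, whose complements are
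not commensurable with any fibered knot complement in a
$\ZZ/2\ZZ$-homology sphere. Boileau, Boyer, Cebanu and Walsh
\cite{BBCW} later showed that a non-fibered hyperbolic knot in $S^3$
without hidden symmetries is commensurable with no other knot in
$S^3$. These results restrict both the number of cusps and the
homology. To see which of the two is responsible, we ask:

\begin{question}
  Which 1-cusped hyperbolic 3-manifolds are finitely covered by the
  complement of a fibered knot?
\end{question}

Here the knot may lie in any closed orientable 3-manifold, and
\emph{fibered} means that it is the binding of an open book. Thus the
cover must have one cusp, and its fiber must have one boundary curve.

The \emph{longitude} $\lambda$ of an orientable 1-cusped manifold $M$
is the primitive class in $H_1(\bdry M;\ZZ)$, unique up to sign, which
has finite order in $H_1(M;\ZZ)$. We'll call $M$ \emph{odd} if this
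order is odd. Our main result is a complete answer to the question:

\begin{main_theorem}
  An orientable 1-cusped hyperbolic 3-manifold is finitely covered by
  the complement of a fibered knot if and only if it is odd. When it
  is, the knot can be taken to lie in a closed hyperbolic 3-manifold.
\end{main_theorem}

The complement of a null-homologous knot is odd, and so is that of any
knot in a $\ZZ/2\ZZ$-homology sphere. In particular:

\begin{corollary}
  Every hyperbolic knot complement in $S^3$, or in any
  $\ZZ/2\ZZ$-homology sphere, is finitely covered by the complement of
  a fibered knot.
\end{corollary}

So for the manifolds in the main theorem of \cite{CD}, the obstruction
disappears once the homology of the ambient manifold is allowed to
grow. It does have to grow: a fibered cover of a non-fibered manifold
has larger first Betti number \cite[Lemma~2.1]{CD}. For the same
reason, our theorem doesn't settle the question of \cite{CD} in its
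original form. We also leave open whether a manifold which is not odd
always has a 1-cusped fibered cover. Its fiber would need to have an
even number of boundary curves.

The proof has two ingredients. The first is a way to merge cusps.
Starting from a suitable cover with an odd number of cusps, we pass to
a further cover, cut along lifts of an embedded surface, and reglue so
that only one cusp remains. Surgery on covers is a standard tool for
Fuchsian groups (see e.g.~\cite{Everitt}), but here each cut changes
many cusps at once, and the work lies in isolating one of them. The
result no longer covers the manifold we started from, so it doesn't
inherit a fibration. The second ingredient is a version of Agol's
fibering argument \cite{Agol08}, in the sutured form due to Friedl and
Kitayama \cite{FK}, where all the cohomology classes used vanish on
the surfaces along which we reglue. Such classes survive the surgery.

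Parity is a constraint throughout. If a 3-manifold has a spin
structure restricting to the Lie spin structure on every cusp, then it
and all its finite covers have an even number of cusps \cite{Baer}.
So we can't just pass to a deep cover and start there. Instead we keep
hold of a surface with an odd number of boundary curves, and prove a
form of virtual specialness which respects it.

Section~\ref{parity} shows that oddness is necessary and records some
ways of counting cusps. Section~\ref{sutured} contains what we need
about sutured manifolds, and Section~\ref{cubes} what we need about
cubulated groups. In Section~\ref{merging} we merge cusps.
Section~\ref{parabolics} uses this to remove the parabolics from the
guts of a surface, and Section~\ref{pf_of_main_thm} proves the main
theorem.

\section{Parity}\label{parity}

All manifolds and surfaces are orientable. We identify a cusped
hyperbolic manifold with its compact core. Note that a 1-cusped
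manifold $M$ is odd if and only if some class in $H^1(M;\ZZ)$ takes an
odd value on $\bdry M$. Equivalently, $M$ contains a surface whose
boundary consists of an odd number of essential curves.

\begin{proposition}\label{necessary}
  If a 1-cusped manifold $M$ is finitely covered by the complement of
  a fibered knot, then $M$ is odd.
\end{proposition}

\begin{proof}
Let $F$ be the fiber in the cover $N$. As $\bdry F$ is
null-homologous, it covers $\lambda$ with a degree $d$ which is a
multiple of the order of $\lambda$. Trivialize $TM$, and pull back to
$TN$. A simple curve in a boundary torus carries a frame made of its
tangent, its normal in the torus, and the inward normal. This gives an
element of $\pi_1(SO(3))=\ZZ/2\ZZ$, and the element for $\bdry F$ is
$d$ times that for $\lambda$. Since $\bdry F$ is null-homologous in
$F$, we can also compute the former using a trivialization of $TF$,
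which gives $\chi(F) \bmod 2$. As $\chi(F)$ is odd, so is $d$.
\end{proof}

\begin{lemma}\label{double}
  Let $F$ be a surface in a cusped manifold whose boundary consists of
  an odd number of essential curves. Then the double cover dual to $F$
  has an odd number of cusps.
\end{lemma}

\begin{proof}
A cusp has one preimage if it contains an odd number of curves of
$\bdry F$, and two otherwise. An odd number of cusps are of the first
kind.
\end{proof}

\begin{lemma}\label{degree}
  Let $M$ be 1-cusped, and let $\alpha$ be a slope on which some class
  in $H^1(M;\ZZ)$ is odd. Let $N$ be a finite cover in which every
  curve over $\alpha$ has the same odd degree $\ell$. Then the number
  of cusps of $N$ is congruent mod $2$ to the degree of $N$.
\end{lemma}

\begin{proof}
The image of $\pi_1(\bdry M)$ in $H_1(M;\ZZ/2\ZZ)$ has order two, so
it is generated by $\alpha$. As $\alpha$ permutes the sheets evenly,
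so does a dual slope $\beta$. On a cusp of degree $d$, the number of
orbits of $\beta$ divides $\ell$, so $\beta$ has sign $(-1)^{d-1}$
there. Now multiply over the cusps.
\end{proof}

\begin{rmk}\label{cyclic}
  Suppose $\phi\in H^1(M;\ZZ)$ takes an odd value on $\bdry M$, and
  $\alpha\neq\lambda$ is a slope. Let $2^k$ be the largest power of
  $2$ dividing $\phi(\alpha)$. The $2^k$-fold cyclic cover dual to
  $\phi$ is 1-cusped, $\alpha$ lifts to it, and $\phi/2^k$ is an
  integral class there which is odd on $\alpha$.
\end{rmk}

\section{Sutured manifolds}\label{sutured}

We write $x$ for the Thurston norm \cite{Thurston}. A surface in a
hyperbolic manifold is \emph{taut} if it is norm minimizing and all
its components have negative Euler characteristic. Such a surface is
essential. For sutured manifolds see \cite{Gabai83, Scharlemann}. We
need three facts.
\begin{itemize}
\item[(S1)] Taut surfaces and taut sutured manifolds stay taut in
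  finite covers. Decomposing along product discs and $\pi_1$-injective
  product annuli preserves tautness \cite[\S 3]{FK}.
\item[(S2)] If $G$ is taut, every non-zero class in $H^1(G;\ZZ)$ is
  dual to an incompressible surface which gives a taut decomposition
  \cite[Theorem~2.6]{Scharlemann}.
\item[(S3)] Connected taut sutured manifolds have a complexity, with
  values in a well-ordered set, which does not increase under taut
  decompositions. It strictly decreases under a decomposition as in
  (S2) when $G$ has no essential product discs
  \cite[\S 4]{Gabai83}, \cite[Theorem~3.5]{FK}.
\end{itemize}

\begin{defn}
  A \emph{reduction} of a cusped manifold $N$ is a sequence of taut
  sutured manifolds $N=G_0\supset G_1\supset\dots\supset G_n$, each
  obtained from the last by decomposing along either
  \begin{itemize}
  \item[(a)] an incompressible surface dual to the restriction of a
    class in $H^1(N;\ZZ)$, or
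  \item[(b)] product discs and $\pi_1$-injective product annuli.
  \end{itemize}
  We call $G_n$ the \emph{guts} of the reduction. The fundamental
  groups of its components inject into $\pi_1(N)$, and are the
  \emph{guts groups}.
\end{defn}

By (S1), reductions lift to finite covers.

\begin{lemma}\label{fibers}
  Suppose $N$ has a reduction which begins with a surface $S$ and has
  trivial guts groups. Then $N$ fibers, and $[S]$ lies in the closure
  of a fibered cone.
\end{lemma}

\begin{proof}
The guts are taut balls, hence products. Start with the vertical
vector field on them and reglue, as in
\cite[Construction~4.16]{Gabai87}. We get a non-singular flow on $N$
which is positively transverse to the surfaces of type (a), and
tangent to $\bdry N$ and to the surfaces of type (b).

Call a closed 1-form $\omega$ on $N$ \emph{positive on $G_i$} if there
are $c>0$ and $C$ so that $\int\omega\geq cL-C$ on every orbit segment
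of length $L$ in $G_i$. Every form is positive on $G_n$, and steps of
type (b) don't affect positivity. Suppose $\omega$ is positive on
$G_{i+1}$, which is obtained from $G_i$ by cutting along a surface
dual to the closed form $\eta$. On a segment crossing this surface $m$
times, $\int\eta=m+O(1)$ and $\int\omega\geq cL-(m+1)C$. So
$k\eta+\omega$ is positive on $G_i$ for all large $k$. By induction
there is a form which is positive on $N$, and its class can be taken
arbitrarily close to the ray through $[S]$. Averaging such a form
along the flow makes it non-singular, so its class lies in a fibered
cone \cite{Thurston}.
\end{proof}

Let $A$ be a closed surface group or a finitely generated subgroup of
a right-angled Artin group. Put $A_0=A$, and let $A_{i+1}$ be the
kernel of $A_i\to (H_1(A_i)/\mathrm{torsion})\otimes\ZZ/3\ZZ$. Then
$\bigcap A_i=1$ \cite{KS}. The next lemma is Agol's argument, applied
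to a quotient of $\pi_1(N)$ instead of to $\pi_1(N)$ itself.

\begin{lemma}\label{agol}
  Suppose $N$ has a reduction and $\rho\maps\pi_1(N)\to A$ is onto.
  Let $N_i$ be the cover corresponding to $\rho^{-1}(A_i)$. For some
  $i$, the lifted reduction of $N_i$ can be continued, using only
  classes pulled back from $H^1(A_i;\ZZ)$, until $\rho$ kills every
  guts group.
\end{lemma}

\begin{proof}
In $N_i$, cut the guts along essential product discs as far as
possible. If a class from $H^1(A_i;\ZZ)$ is non-zero on the guts,
decompose along it using (S2), and repeat. This stops by (S3). Every
guts group now maps into $A_{i+1}$, so the guts lift homeomorphically
to $N_{i+1}$, where we carry on.

Suppose that at every level some guts group has non-trivial image. By
K\"onig's lemma there is an infinite sequence of such components, each
arising from the one before. Their complexity is eventually constant,
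and from then on each is a homeomorphic lift of the last. Then the
image of its group lies in every $A_i$, a contradiction.
\end{proof}

\section{Retractions of cubulated groups}\label{cubes}

In this section $\pi$ is a torsion-free hyperbolic group acting
geometrically on a CAT(0) cube complex $X$. Closed hyperbolic
3-manifold groups have such actions \cite{KM, BW}, as do all
torsion-free hyperbolic groups which are virtually compact special
\cite[Ch.~7]{Wise}. We use the following.
\begin{itemize}
\item[(C1)] The complex $X/\pi$ is virtually special \cite{Agol13}.
  Each quasiconvex subgroup acts cocompactly on a convex subcomplex,
  which we call a \emph{core} \cite{Haglund}.
\item[(C2)] Any product of finitely many cosets of quasiconvex
  subgroups is closed in the profinite topology \cite{HW08, Minasyan}.
\item[(C3)] Given finitely many quasiconvex subgroups $L_i$ and a
  finite index subgroup $\Gamma$, there is a hyperbolic virtually
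  compact special quotient of $\pi$ in which each $L_i$ has finite
  image, and whose kernel is normally generated by subgroups of the
  $L_i\cap\Gamma$. This is Wise's Special Quotient Theorem
  \cite[Ch.~12]{Wise}; the $L_i$ need not be malnormal.
\end{itemize}
Two subgroups are \emph{independent} if each meets every conjugate of
the other trivially. The distance between two hyperplanes means the
distance between their carriers.

\begin{lemma}\label{crossing}
  Let $Z$ and $Z'$ be cores of independent quasiconvex subgroups.
  There are a number $n$ and a finite index normal subgroup $\pi_0$
  with the following property. If the hyperplanes dual to a geodesic
  of length $n$ all cross one translate of $Z$, then for each
  $g\in\pi$ one of them has no $\pi_0$-translate crossing $gZ'$.
\end{lemma}

\begin{proof}
By independence, translates of $Z$ and $Z'$ can fellow travel only for
a bounded distance. On the other hand, any two geodesics joining a
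pair of distant hyperplanes fellow travel for a long way. So there is
a $D$ such that two hyperplanes at distance at least $D$ can't both
cross a translate of $Z$ and both cross a translate of $Z'$. As $X$ is
finite dimensional, there is an $n$ such that every geodesic of length
$n$ crosses two hyperplanes at distance at least $D$.

Up to translation, only finitely many pairs $W_1,W_2$ at distance
between $D$ and $n$ cross a common translate of $Z$. For such a pair
let $E_i$ be the set of $g$ for which $W_i$ crosses $gZ'$. It is a
finite union of double cosets of quasiconvex subgroups, and $E_1\cap
E_2=\emptyset$. By (C2) we can choose $\pi_0$ to miss all the sets
$E_1E_2^{-1}$. Then no translate of $Z'$ is crossed by
$\pi_0$-translates of both $W_1$ and $W_2$.
\end{proof}

The next lemma uses the canonical retraction of Haglund and Wise
\cite{HW08}, as described by Shepherd \cite{Shepherd}. It is close to
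\cite[Corollary~5.8]{HW12} and \cite[Theorem~1.6]{Shepherd}. We give a
proof because we need all of $Q$, not just a finite index subgroup.

\begin{lemma}\label{retract}
  Let $Q,L_1,\dots,L_s$ be quasiconvex, with each $L_i$ independent of
  $Q$. There are a finite index subgroup $K\supset Q$ and a retraction
  $r\maps K\to Q$ which kills $K\cap gL_ig^{-1}$ for all $i$ and all
  $g\in\pi$.
\end{lemma}

\begin{proof}
Let $Z$ and $Z_i$ be cores for $Q$ and $L_i$. Choose $\pi_0$ to
satisfy Lemma~\ref{crossing} for each pair $Z,Z_i$. By (C1) we can
also assume that distinct edges at a vertex are dual to distinct
$\pi_0$-orbits of hyperplanes, and that two such edges span a square
whenever these orbits contain crossing hyperplanes.

Each orbit $v$ defines an involution of the vertices of $Z$: move
along the edge of $Z$ dual to $v$ if there is one, and otherwise stay
put. As $Z$ is convex, orbits containing crossing hyperplanes give
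commuting involutions. Fix a vertex $z\in Z$. For a vertex $y\in X$,
follow a path from $z$ to $y$, and apply to $z$ the involutions of the
hyperplanes crossed. The result $\iota(y)$ doesn't depend on the path,
and $\iota$ is the identity on $Z$.

Let $K$ be the set of $k$ for which there is an $a\in Q$ with $k\in
\pi_0a$ and $\iota(kz)=az$, and put $r(k)=a$. Since $k$ and $a$
permute the orbits in the same way, $\iota(ky)=r(k)\iota(y)$ for all
$y$. It follows that $K$ is a subgroup and $r$ is a retraction onto
$Q$. The involutions also define an action of $\pi_0$ on the finite
vertex set of $Z/(Q\cap\pi_0)$. The stabilizer of $z$ lies in $K$, so
$K$ has finite index.

Now let $k\in K\cap gL_ig^{-1}$ and $y\in gZ_i$. As $y$ and $k^my$ are
joined by a path in $gZ_i$, every hyperplane separating $\iota(y)$
from $r(k)^m\iota(y)$ has a $\pi_0$-translate crossing $gZ_i$. By
Lemma~\ref{crossing}, these points are a bounded distance apart, so
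$r(k)=1$.
\end{proof}

A special cover of $X/\pi$ will usually unwrap a given surface an even
number of times. Here is a substitute which doesn't.

\begin{proposition}\label{odd_special}
  Let $Q$ be a quasiconvex closed surface subgroup, and let
  $H_1,\dots,H_s$ be quasiconvex subgroups independent of $Q$. There
  are a finite index subgroup $K$ with $[Q:Q\cap K]$ odd, and a
  homomorphism $\rho$ from $K$ to a right-angled Artin group which is
  injective on $K\cap gH_jg^{-1}$ for all $j$ and all $g\in\pi$.
\end{proposition}

\begin{proof}
Let $Z_j$ be a core for $H_j$. Take a core $Z$ for $Q$ which is thick
enough to be crossed by every hyperplane whose stabilizer meets $Q$
non-trivially. Choose $n$ and $\pi_0$ to satisfy Lemma~\ref{crossing}
for each pair $Z_j,Z$. Call a hyperplane \emph{good} if none of its
$\pi_0$-translates crosses $Z$. This notion is invariant under
$\pi_0Q$, and in that group the stabilizers of good hyperplanes are
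independent of $Q$. Lemma~\ref{retract} gives a finite index subgroup
$K_1$ of $\pi_0Q$ and a retraction $r\maps K_1\to Q$ which kills them.

We want every $k\in K$ to satisfy the following for all good $V$ and
$W$:
\begin{enumerate}
\item Either $k$ preserves $V$ and its sides, or $d(V,kV)>n$.
\item If $d(V,W)\leq n$ and $V$ doesn't cross $W$, then $V$ doesn't
  cross $kW$.
\end{enumerate}
The elements of $K_1$ violating these conditions form the conjugates
of finitely many double cosets $UgU'$. Here $U$ and $U'$ are
quasiconvex subgroups killed by $r$, and $1\notin UgU'$. Choose a
normal subgroup $Q_1$ of $3$-power index in $Q$ which contains none of
the non-trivial elements $r(g)$. By (C2), choose a finite index normal
subgroup $\Gamma$ of $K_1$ missing all the $UgU'$. Put
\[
  K=\{k\in K_1 : r(k)\in Q_1 \text{ and } k\,r(k)^{-1}\in\Gamma\}.
\]
This is a finite index subgroup with $K\cap Q=Q_1$. It misses every
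conjugate of $UgU'$, by the first condition when $r(g)\neq1$ and by
the second when $r(g)=1$.

Take the right-angled Artin group with a generator for each $K$-orbit
of good hyperplanes, two generators commuting when their orbits
contain crossing hyperplanes. Co-orient the good hyperplanes
$K$-invariantly. Reading off the good hyperplanes crossed by a path
from $y$ to $ky$ defines $\rho(k)$.

It suffices to show that a geodesic in $gZ_j$ of length at least $n$
spells a non-trivial word. The word is non-empty by
Lemma~\ref{crossing}. Suppose the geodesic crosses good hyperplanes
$V$ and $V'$ in the same orbit. By (1), a shortest path from $V$ to
$V'$ has length more than $n$. Its edges are dual to hyperplanes which
separate $V$ from $V'$, and hence cross our geodesic between them. By
Lemma~\ref{crossing}, one of the first $n$ is a good hyperplane $W$.
By (1) and (2), the generator of $W$ is different from that of $V$ and
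doesn't commute with it. So no two letters of the word can cancel.
\end{proof}

\section{Merging cusps}\label{merging}

A \emph{cutting surface} in a 1-cusped hyperbolic manifold $M$ is a
connected embedded quasi-Fuchsian surface $\Sigma$ with non-empty
boundary. In particular it has no accidental parabolics. Let $\alpha$
be its slope. For large $\ell$, the orbifold filling
$Y=M(\ell\alpha)=\HH^3/\Lambda$ is hyperbolic, and its singular locus
is the core geodesic $\gamma$. The surface caps off to a 2-orbifold
which we also call $\Sigma$. It is incompressible, since a compressing
disc with at most one cone point would give a compression or an
accidental parabolic in $M$. It is not a virtual fiber, since then its
complement would consist of $I$-bundles with vertical singular locus,
and the original surface would be a virtual fiber too. So $\Sigma$ is
quasi-Fuchsian in $Y$.

Call the lifts of $\gamma$ and $\Sigma$ to $\HH^3$ \emph{lines} and
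\emph{planes}. The rotation about a line preserves each plane it
meets, and has only one fixed point there. So a line meets a plane at
most once, and projects to a geodesic in the tree dual to the planes.
This has two consequences.
\begin{itemize}
\item[(F1)] The group of $\Sigma$ is \emph{independent of $\gamma$},
  meaning that none of its infinite order elements preserves a line.
\item[(F2)] There is a $c_0$ such that if two planes are joined by a
  segment of a line longer than $c_0$, then no other line meets both.
  Indeed, the planes are far apart, and distinct lines can't fellow
  travel for long.
\end{itemize}

By a \emph{cover} of $Y$ we mean a finite cover $N$ which is a
manifold, possibly disconnected. The components of the preimage of
$\gamma$ are its \emph{cycles}. Deleting them gives a cover $N^\circ$
of $M$, with one cusp for each cycle. When $\ell$ is odd, $Y$ has
covers of odd degree: take a torsion-free finite index normal subgroup
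$\Gamma$, and the preimage of a Sylow 2-subgroup of $\Lambda/\Gamma$.

We call $(Y,\gamma,\Sigma)$ a \emph{filling}. We use the same word
when $Y$ is replaced by a cover with one cycle, and $\Sigma$ by a
component of its preimage. A line still meets a plane at most once,
and (F1) and (F2) still hold.

Fix a cover $N$, and a union $\cF$ of components of the preimage of
$\Sigma$. Say $\cF$ is \emph{ample} if every cycle meets it over every
point of $\Sigma\cap\gamma$. For instance, the whole preimage is
ample. The components of $\cF$, and of its preimages in covers of $N$,
are \emph{ports}. The goal of this section is:

\begin{theorem}\label{merge}
  Suppose $N$ has an odd number of cycles and $\cF$ is ample. Then $Y$
  has a cover $N'$ with exactly one cycle, obtained from a cover of
  $N$ containing a copy of $N$ by cutting along ports and regluing.
\end{theorem}

Regluing always commutes with the projection to $Y$. Thus $N'$ cut
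along its ports covers $N$ cut along $\cF$, and contains a copy of it.
In particular, a homomorphism on $\pi_1(N)$ which kills the components
of $\cF$ induces one on $\pi_1(N')$: represent it by a map to an
aspherical space which is constant on $\cF$.

We begin with two lemmas. A cover $B$ of a connected cover $N$ is
\emph{deep relative to $H$} if $\pi_1(B)=H\Gamma$ for a sufficiently
small finite index normal subgroup $\Gamma$ of $\pi_1(N)$.

\begin{lemma}\label{segments}
  Let $N$ be connected, let $H<\pi_1(N)$ be quasiconvex and
  independent of $\gamma$, and let $\cP$ be a finite set of planes.
  \begin{enumerate}
  \item Segments of lines joining two planes of $H\cP$ have length
    bounded by some $c$.
  \item Given $C$, let $B$ be deep relative to $H$. Suppose a segment
    of a line, of length at most $C$, joins $P$ to $\delta P'$, where
    $P,P'\in\cP$ and $\delta\in\pi_1(B)$. Then an element of
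    $\pi_1(N)$ preserving $P$ carries it to a segment joining $P$ to a
    plane of $HP'$.
  \end{enumerate}
  In particular, if a cycle of $B$ meets the image of $\cP$ at some
  point, it misses this image at all distances in $(c,C]$ from that
  point.
\end{lemma}

\begin{proof}
A segment as in (1) lies in a bounded neighborhood of the two planes
and an orbit of $H$. By independence it stays near each of these for
only a bounded time. For (2), let $U$ and $U'$ be the stabilizers of
$P$ and $P'$ in $\pi_1(N)$. The $g$ for which such a segment joins $P$
to $gP'$ form finitely many double cosets $UgU'$. By (C2) applied to
$HUgU'$, those which miss $H$ also miss $\pi_1(B)$. So $\delta=uhu'$
with $u\in U$, $h\in H$ and $u'\in U'$, and $u^{-1}$ is the required
element.
\end{proof}

\begin{lemma}\label{far}
  Let $N$ be connected, $\cF$ ample, $F$ a port of $N$, and $B$ deep
  relative to $\pi_1(F)$. Regard $F$ as a port of $B$, and call a port
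  of $B$ \emph{far} if its group is independent of $\pi_1(F)$ in
  $\pi_1(B)$. Then the union of the far ports is ample, and every
  segment of a cycle from $F$ to itself meets a far port.
\end{lemma}

\begin{proof}
Let $H=\pi_1(F)$. A plane whose stabilizer meets $H$ non-trivially
comes within a bounded distance of the plane of $F$. So these planes
fall into finitely many $H$-orbits; let $\cP$ be a set of
representatives. Every port which is not far is in the image of $\cP$.
Now apply Lemma~\ref{segments}, with $C-c$ larger than the length of
any cycle of $N$. After meeting a port which is not far, a cycle meets
only far ports at distances in $(c,C]$, and it does so over every
point of $\Sigma\cap\gamma$. Also, a line meets the plane of $F$ only
once, so by Lemma~\ref{segments}(2) a segment from $F$ to itself is
longer than $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{merge}]
\emph{Step 1: Regular ports.} To glue two ports together we need them
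to be isomorphic as covers of $\Sigma$. Given $F$ and $B$ as in
Lemma~\ref{far}, Lemma~\ref{retract} provides a finite index subgroup
$K<\pi_1(B)$ and a retraction $r\maps K\to\pi_1(F)$ killing the far
ports. Choose a finite index normal subgroup $\Gamma$ of $\Lambda$
inside $K$, and set
\[
  K'=\{k\in K : k\,r(k)^{-1}\in\Gamma\}, \qquad
  K''=\{k\in\Gamma : r(k)\in\Gamma\}.
\]
Call a port \emph{regular} if it is the regular cover of $\Sigma$
determined by $\Gamma$. In the covers corresponding to $K'$ and $K''$,
every port over a far port is regular. The port $F$ lifts
homeomorphically to the first cover, and has a regular port over it in
the second. We'll use this construction finitely many times, and we
take the same $\Gamma$ for all of them.

\emph{Step 2: Making every cycle meet a regular port.} For each port
$F$ of $N$, take two copies of the corresponding cover $K'$. Cut along
the three copies of $F$ and reglue by a 3-cycle. Call the result of
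doing this for all $F$ the cover $N_1$. Adding the copies doesn't
change the parity of the number of cycles, and neither does regluing
by even permutations. So $N_1$ has an odd number of cycles. Each of
them contains either a whole cycle of one of the new pieces, or a
segment in a new piece from $F$ to itself. By Lemma~\ref{far}, each
meets a regular port along which we haven't yet cut.

\emph{Step 3: Isolating a cycle.} By (F1) and Lemma~\ref{retract},
some cover of a component of $N$ has an integral cohomology class
which vanishes on the preimage of $\Sigma$ and is non-zero on some
cycle. Pull it back to a regular cover $B_0$ of $Y$. A generic integer
combination $\theta$ of its translates vanishes on all ports and is
non-zero on every cycle. For a connected cover $B$ of $B_0$, let
$B^\infty$ be the infinite cyclic cover determined by $\theta$. Ports
lift to $B^\infty$. The cycles lift to finitely many properly embedded
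copies of $\RR$, which we call \emph{strands}.

\begin{claim}\label{block}
  There is a cover $B$ of $B_0$ in which every cycle meets a regular
  port, and a regular port $\tilde F\subset B^\infty$ meeting each
  strand at most once, with the following property. Call a strand
  \emph{active} if it meets $\tilde F$. For each active strand $s$ and
  each $p\in\Sigma\cap\gamma$, there is a regular port $E(s,p)$ which
  meets $s$ exactly once, over $p$, and meets no other active strand.
\end{claim}

To prove this, fix a port $F$ of $B_0$. For each point $y$ where $F$
meets a cycle, and each $p$, choose a segment $\sigma(y,p)$ of that
cycle which starts at $y$ and ends on a port, over $p$. Take it longer
than $c_0$ and than the constant $c$ in the proof of Lemma~\ref{far}.
Lift $F$ and these segments to $B_0^\infty$. There is a bound $C$ for
the length of any segment of a strand joining $F$ to itself, or to the
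terminal port of some $\sigma(y,p)$.

Let $B_1$ be a cover of $B_0$ which is deep relative to $\pi_1(F)$.
The lifts of the $\sigma(y,p)$ starting on $F\subset B_1$ end on far
ports. Apply Lemma~\ref{segments}(2) with this $C$, noting that the
stabilizer of the plane of $F$ in $\pi_1(B_0)$ is $\pi_1(F)$. Together
with (F2), it shows that in $B_1^\infty$ no segment joins $F$ to
itself, and that $\sigma(y,p)$ is the only segment joining $F$ to its
terminal port.

Apply Step 1 to $F\subset B_1$. Let $B$ correspond to $K''$, and let
$\tilde F$ be the regular port over $F$. Suppose the strand $s$ meets
$\tilde F$ at a point $\tilde y$ over $y$. Let $E=E(s,p)$ be the
terminal port of the lift of $\sigma(y,p)$ at $\tilde y$. Any segment
from $\tilde F$ to $E$ is a lift of $\sigma(y,p)$, starting at some
$\tilde y'$. Join the two segments by paths in $\tilde F$ and $E$. The
resulting loop represents an element $au\in K''$, where $a\in\pi_1(F)$
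comes from the first path and $u$ lies in the group of a far port.
Then $a=r(au)\in\Gamma$, so $\tilde y'=\tilde y$. This proves the
claim.

Now take four copies of $B^\infty$, and a non-trivial deck
transformation $\tau$ which preserves every strand. Let $s$ be active,
let $E=E(s,p)$ for some $p$, and let $h$ be large. Given $a,b\in S_4$,
cut the four copies along $\tilde F$, $E$, $\tau^h\tilde F$ and
$\tau^hE$, and reglue by $a$, $b$, $a^{-1}$ and $b^{-1}$ respectively.
A strand other than $s$ misses one of $\tilde F$ and $E$, together
with its translate. It crosses the other port and its translate with
the same intersection number, so its four copies come out unpermuted.
The copies of $s$ are permuted by a commutator of $a^{\pm1}$ and
$b^{\pm1}$, and this can be any even permutation we like. Call these
four ports, or any translate of them by a power of $\tau$, a
\emph{slot} on $s$.

\emph{Step 4: Connecting everything to the slots.} A \emph{switch}
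means cutting along two regular ports and regluing them crosswise. We
make the following switches in the union of $N_1$ and the four copies
of $B^\infty$. Translates are always by powers of $\tau$.
\begin{itemize}
\item[(i)] Choose uncut regular ports of $N_1$ meeting all its cycles.
  Switch each with a translate of $\tilde F$ in the first copy.
\item[(ii)] For each of the four copies and each strand, switch a
  regular port meeting this strand with a translate of $\tilde F$ in
  that copy.
\item[(iii)] For each pair $s\neq s'$ of active strands, where $s'$
  meets $\tilde F$ over $p$, switch translates of $E(s,p)$ and $\tilde
  F$ so as to match the point on $s$ with the point on $s'$. Do this
  in the first copy and, at the same ports, in the second.
\end{itemize}
If necessary, add one more switch of type (ii) to make the total
number even. Call the ports of $B^\infty$ used here \emph{sites}. We
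use a new site for each purpose, so every site is left alone in at
least two of the four copies. Before and after each site, place a slot
on every active strand. Translate the sites and slots far apart, so
that they occupy disjoint segments of each strand. Then replace
$B^\infty$ by its quotient by a high power of $\tau$.

With all the slots trivial, we now have a cover of $Y$ with an odd
number of cycles. Indeed, before switching there were an odd number,
and each switch changes the parity by the same amount. Every cycle
passes through a switch, by (i) and (ii). Every switch involves a
translate of $\tilde F$, so a cycle passing through it has either just
left a slot or is about to enter one. Thus every cycle passes through
a slot.

\emph{Step 5: An Eulerian circuit.} Form the directed graph whose
vertices are the slots, and whose edges are the arcs of cycles from
one slot to the next. Each vertex has four incoming and four outgoing
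edges. Consecutive slots on an active strand are joined by at least
two parallel edges. By (iii), for any two active strands there are two
parallel edges from a slot on one to a slot on the other. So the graph
has a spanning tree of doubled edges. In particular it has an Eulerian
circuit.

At each vertex, this circuit matches incoming with outgoing edges, and
the matching differs from that of the trivial slot by an element of
$S_4$. An even number of these permutations are odd, since both
matchings divide the edges into an odd number of circuits.
Interchanging two parallel edges in the Eulerian circuit gives another
Eulerian circuit, and changes the parity at just their two endpoints.
Using the spanning tree, we can therefore make all the permutations
even. Realize them in the slots. The resulting cover $N'$ has one
cycle.
\end{proof}

\section{Removing parabolics from the guts}\label{parabolics}

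Every class on a 1-cusped manifold vanishes on $\lambda$, so we can
never use Lemma~\ref{agol} to remove $\lambda$ from the guts. We'll
get rid of it by hand, using a taut surface with a different slope.

Recall that if an essential surface has an accidental parabolic, then
there is an embedded annulus from a non-peripheral curve on the
surface to the boundary torus, with interior disjoint from the surface
\cite{CL}. Surgery along this annulus preserves the homology class and
Euler characteristic, and adds two boundary curves. So a taut surface
with as many boundary curves as possible in its class has no
accidental parabolics.

\begin{lemma}\label{slope}
  An odd hyperbolic manifold $M$ has an odd 1-cusped finite cover
  containing a taut surface $J$ without accidental parabolics, whose
  boundary is non-empty and has slope different from the longitude.
\end{lemma}

\begin{proof}
By \cite{CS, CL}, $M$ contains cutting surfaces with two different
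slopes (see \cite[\S 5]{MZ}). Let $\Sigma$ be one with slope
$\alpha\neq\lambda$. By Remark~\ref{cyclic}, we can assume some class
is odd on $\alpha$. Form a filling $(Y,\gamma,\Sigma)$ with $\ell$
odd. Take a connected cover $N_0$ and a component $F$ of the preimage
of $\Sigma$, and let $Q=\pi_1(F)$.

Choose $t\in\pi_1(N_0)$ whose fixed points lie on opposite sides of
the limit circle of $Q$ and are not endpoints of lines. After
replacing $t$ by a high power, Klein's combination theorem shows that
$H=\langle Q,t\rangle$ is a convex cocompact free product
$Q*\langle t\rangle$. The other $H$-translates of the limit circle lie
in the $Q$-translates of small discs about the fixed points of $t$.
The axis of an element of $H$ not conjugate into $Q$ follows a
translate of the axis of $t$ for a long way. It follows that $H$ is
independent of $\gamma$. It also follows that in $Z=\HH^3/H$, the
surface $F$ has intersection number $\pm1$ both with a loop
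representing $t$ and with the image of some line. Note that $F$
generates $H_2(Z)$. We also write $t$ for the loop, taken disjoint
from the lines.

Choose a small $\epsilon$, less than the systole of $M$, so that $t$
projects to the $\epsilon$-thick part of $M$. Consider pleated
surfaces in covers of $M$ which have no accidental parabolics and
Euler characteristic at least $\chi(F^\circ)$. The $\epsilon$-thin
part of such a surface consists of cusps, so its thick part is
connected and has diameter bounded by some $D$. Let $W\subset Z$ be a
compact connected set which carries $\pi_1(Z)$, and contains $F$ and
the $D$-neighborhood of $t$ in the complete metric on $Z^\circ$.

Let $B$ be a cover of $N_0$ deep relative to $H$. By (C2), $W$ embeds
in $B$. By Lemma~\ref{segments}, the components of the preimage of
$\Sigma$ which miss $W$ form an ample set. Let $N$ consist of two
copies of $B$ and a cover of $Y$ of odd degree. Take these ports in
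the first two, and the whole preimage of $\Sigma$ in the third. By
Lemma~\ref{degree}, $N$ has an odd number of cycles, so
Theorem~\ref{merge} gives a cover $N'$ with one cycle which contains
$W$. By Lemma~\ref{degree} again, $N'$ has odd degree, so $N'^\circ$
is odd.

Let $J\subset N'^\circ$ be a taut surface homologous to $F^\circ$,
with no accidental parabolics. Some component $J_0$ has non-zero
intersection number with $t$, and $\chi(J_0)\geq\chi(F^\circ)$. After
pleating, the thick part of $J_0$ meets $t$ and so lies in $W$. Thus
$J_0$ lifts to $Z^\circ$, still with non-zero intersection number with
$t$. If $J_0$ were closed, it would be homologous in $Z$ to a non-zero
multiple of $F$, and so would meet a line. This is impossible, so
$J_0$ has boundary. Its boundary curves map into $H$, which is
independent of $\gamma$. So they have slope $\alpha$.
\end{proof}

\begin{proposition}\label{no_parabolics}
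  An odd hyperbolic manifold has an odd 1-cusped finite cover $M_1$
  containing a surface $J$ as in Lemma~\ref{slope} and a taut surface
  $S$ such that:
  \begin{enumerate}
  \item The boundary of $S$ consists of an odd number of coherently
    oriented curves, and $S$ has no accidental parabolics.
  \item Some reduction of $M_1$ beginning with $S$ has no parabolics
    in its guts groups.
  \item $x([S])=x([S]-[J])+x([J])$.
  \end{enumerate}
\end{proposition}

\begin{proof}
Take $M_1$ and $J$ from Lemma~\ref{slope}, and a class $\phi$ taking
an odd value on $\bdry M_1$. As the slope $\alpha$ of $J$ is not
$\lambda$, the class $[J]$ vanishes on $\bdry M_1$. For $k\geq k_0$,
the function $x(\phi+k[J])$ is affine in $k$, with slope $x([J])$.
Consider all taut surfaces with coherently oriented boundary which
represent $\phi+k[J]$ for some $k\geq k_0$, and whose boundary meets
$\bdry J$ minimally. Choose one, $T$, for which $T\cap J$ has the
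fewest components. These are then essential in both surfaces. Let $S$
be the oriented double curve sum of $T$ and $J$. As $\bdry T$ is
coherently oriented, $\bdry S$ is isotopic to $\bdry T$, and it has an
odd number of curves.

We have $-\chi(S)=x([T])+x([J])=x([S])$. No component of $S$ is a
sphere, disc or annulus, since the double curves are essential and
$\bdry S$ is coherently oriented. Suppose some component is a torus.
It is null-homologous and contains an annulus of $T$ cut along $J$.
Deleting all the tori gives a taut surface in the class
$\phi+(k+1)[J]$. It meets one of the two push-offs of $J$ in fewer
curves than $T$ does, a contradiction. So $S$ is taut and (3) holds.

Decompose $M_1$ along $S$. Each double curve of $T\cup J$ leaves
behind a product annulus or product disc. Decomposing along these
gives a reduction whose guts are $M_1$ cut along $T\cup J$. A
parabolic in the complement of $T$ has slope $\lambda$, and one in the
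complement of $J$ has slope $\alpha$. This proves (2).

Finally, suppose $S$ has an accidental parabolic. Then there is an
annulus $A$ in the complement of $S$, running from a non-peripheral
curve $c\subset S$ to the core of a suture. This suture meets one of
the product discs $\Delta$ above, and the core arc of $\Delta$ is not
homotopic into $\bdry M_1$. Follow an arc of $A\cap\Delta$ starting on
the suture. If it returns to the suture, it is inessential in $A$, and
the core of $\Delta$ is homotopic into $\bdry M_1$. So it ends on $c$,
and is a spanning arc of $A$ which can be pushed across $\Delta$ into
$S$. As $S$ is $\pi_1$-injective, $c$ is then peripheral in $S$. This
contradiction proves (1).
\end{proof}

\section{Covering by fibered knot complements}\label{pf_of_main_thm}

We first combine Agol's argument with merging.

\begin{lemma}\label{round}
  Let $(Y,\gamma,\Sigma)$ be a filling, and suppose $Y^\circ$ has a
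  reduction with guts disjoint from $\Sigma$. Let $N$ be a connected
  cover and $\cF$ an ample set. Let $F$ be a component of the preimage
  of $\Sigma$ which is not in $\cF$ and meets the cycles an odd number
  of times. Let $\rho\maps\pi_1(N)\to A$ kill the components of $\cF$,
  where $A$ is as in Lemma~\ref{agol}. Then there are
  \begin{itemize}
  \item a cover $N'$ of $Y$ with one cycle,
  \item a component $F'\subset N'$ of the preimage of $\Sigma$ meeting
    this cycle an odd number of times,
  \item a continuation of the lifted reduction of $N'^\circ$, and
  \item a homomorphism $\rho'\maps\pi_1(N')\to A$ killing the new guts
    groups.
  \end{itemize}
  If $\rho$ is injective on $\pi_1(F)$, then $\rho'$ is injective on
  $\pi_1(F')$. If $\rho$ is injective on each guts group of $N^\circ$,
  then the new guts groups are trivial.
\end{lemma}

\begin{proof}
Replace $A$ by the image of $\rho$ and apply Lemma~\ref{agol}. This
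gives a regular cover of $N$ of $3$-power degree, and a continuation
of the reduction whose guts groups are killed by $\rho$. All the new
classes used vanish on the ports. Any component $F'$ over $F$ meets
the cycles an odd number of times. Pass to the double cover dual to
$F'$. It contains a copy of $F'$, and has an odd number of cycles by
Lemma~\ref{double}. Now Theorem~\ref{merge} gives $N'$, which still
contains $F'$.

The original reduction lifts to $N'^\circ$, since $N'$ covers $Y$. Its
guts miss the ports, so they cover the corresponding guts from before
the merging. Hence the continuation lifts too. The classes it uses,
and the homomorphism $\rho$, all kill the ports, so they induce
classes and a homomorphism $\rho'$ on $N'$. These have the required
properties.
\end{proof}

\begin{theorem}\label{main_thm}
  An orientable 1-cusped hyperbolic 3-manifold is finitely covered by
  the complement of a fibered knot if and only if it is odd. When it
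  is, the knot can be taken to lie in a closed hyperbolic 3-manifold.
\end{theorem}

\begin{proof}
One direction is Proposition~\ref{necessary}. Suppose the manifold is
odd, and take $M_1$, $S$ and $J$ from
Proposition~\ref{no_parabolics}. The main step is:

\begin{claim}\label{claim}
  There is an odd 1-cusped finite cover $M_2$ of $M_1$ in which the
  pullback of $[S]$ lies in the closure of a fibered cone.
\end{claim}

Assuming the claim, let's finish the proof. We need to make the
boundary of the fiber connected. Keep the names $S$ and $J$ for the
preimages in $M_2$. Let $e$ be the linear function which equals $x$ on
the fibered cone. Then $e\leq x$, with equality exactly on the closure
of the cone. By Proposition~\ref{no_parabolics}(3) we have
$e([J])=x([J])$. As $J$ is taut, the same holds for each of its
components, so these lie in the closure of the cone. By (S1) the same
reasoning applies in any finite cover of $M_2$.

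Let $\Sigma$ be a component of $J$ with boundary. It is
non-separating, has no accidental parabolics, and has slope
$\alpha\neq\lambda$. So it is a cutting surface. Choose an integral
class $\psi$ in the fibered cone which takes an odd value on $\bdry
M_2$. To find one, add any class with this property to a large even
multiple of an integral class in the cone. By Remark~\ref{cyclic} we
can assume $\psi(\alpha)$ is odd.

Form a filling $(Y,\gamma,\Sigma)$ of $M_2$ with $\ell$ odd, and let
$q=\ell\,|\psi(\alpha)|$. Then $\psi \bmod q$ is defined on
$\pi_1(Y)$. As $q$ is odd, the Sylow construction gives a cover $N$ of
odd degree on which it vanishes. By Lemma~\ref{degree}, $N$ has an odd
number of cycles. Apply Theorem~\ref{merge}, with $\cF$ the whole
preimage of $\Sigma$, to get $N'$. The pullback of $\psi/q$ to
$N'^\circ$ is integral on the complement of the ports $F_i$. So there
are $t_i\in[0,1)$ for which
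\[
  \psi'=\psi/q+\sum t_i[F_i^\circ]
\]
is integral. This class is fibered, as $\psi/q$ lies in an open
fibered cone and the $[F_i^\circ]$ lie in its closure. The meridian of
the cycle of $N'$ covers $\alpha$ with degree $\ell$, and the
$[F_i^\circ]$ vanish on it. So $\psi'$ takes the value $\pm1$ on the
meridian. Hence the fiber has a single boundary curve, meeting the
meridian once. That is, the cycle is a fibered knot in the closed
hyperbolic manifold $N'$.

It remains to prove Claim~\ref{claim}. Let $R$ be a component of $S$
with an odd number of boundary curves. If $R$ is a fiber, then $S$
consists of parallel copies of $R$, and we can take $M_2=M_1$.
Otherwise $R$ is a cutting surface, being non-separating and without
accidental parabolics. It is disjoint from the guts of the reduction
in Proposition~\ref{no_parabolics}. The guts groups have no
parabolics, so they are convex cocompact. By the stability of convex
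cocompact groups, we can choose a filling $(Y,\gamma,R)$ of $M_1$ with
$\ell$ odd in which they all inject and remain convex cocompact. Guts
groups arising later are finitely generated subgroups of these, and so
have the same properties. We'll apply Lemma~\ref{round} twice.

The first application makes the guts independent of an odd surface.
Take a cover of $Y$ of odd degree, and a component $F$ of the preimage
of $R$ which has odd degree. It meets the cycles an odd number of
times. By Lemmas~\ref{far} and~\ref{retract}, there is a further cover
containing $F$ whose group retracts onto $\pi_1(F)$, by a retraction
which kills an ample set not containing $F$. Apply Lemma~\ref{round}
to this retraction. We get a new filling $(Y',\gamma',F')$, where $F'$
meets $\gamma'$ an odd number of times, and a reduction of $Y'^\circ$
with guts disjoint from $F'$. There is a homomorphism on $\pi_1(Y')$
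which is injective on $\pi_1(F')$ and kills the guts groups. So the
guts groups are independent of $\pi_1(F')$.

The second application removes the guts groups altogether. Work in the
new filling, and let $Q=\pi_1(F')$. Let $B$ be a cover of $Y'$ deep
relative to $Q$, and $\pi=\pi_1(B)$. Let $L_i$ be the groups of the
far ports from Lemma~\ref{far}, and let $H_j$ be the guts groups of
$B^\circ$. Then $Q$ is independent of all the $L_i$ and $H_j$, and
each $H_j$ is independent of all the $L_i$. Lemma~\ref{retract} gives
retractions
\[
  r_0\maps K_0\to Q \quad\text{and}\quad r_j\maps K_j\to H_j
\]
from finite index subgroups of $\pi$. All of them kill the conjugates
of the $L_i$, and $r_0$ also kills the conjugates of the $H_j$. Apply
(C3), with $\Gamma$ a finite index normal subgroup contained in $K_0$
and every $K_j$. We get a hyperbolic virtually compact special
quotient $\bar\pi$ in which the $L_i$ are finite, and to which all the
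retractions descend. So $Q$ and the $H_j$ inject into $\bar\pi$. They
are virtual retracts there, and hence quasiconvex.

Let $\bar\Gamma$ be a torsion-free finite index normal subgroup of
$\bar\pi$, and let $\bar K$ consist of those $k$ in the image of $K_0$
with $k\,r_0(k)^{-1}\in\bar\Gamma$. This group contains $Q$, and it is
torsion-free since $r_0$ kills torsion. The subgroups $\bar K\cap
gH_jg^{-1}$, for $g\in\bar\pi$, fall into finitely many conjugacy
classes in $\bar K$. They are killed by $r_0$, and so are independent
of $Q$. Apply Proposition~\ref{odd_special} to them, and pull the
result back to $\pi$. This gives a cover $N$ of $B$, and a
homomorphism $\rho$ from $\pi_1(N)$ to a right-angled Artin group,
such that:
\begin{itemize}
\item Some component over $F'\subset B$ has odd degree.
\item The map $\rho$ is injective on every guts group of $N^\circ$.
\item The map $\rho$ kills every port over a far port, since these
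  have finite image in $\bar\pi$ and the target is torsion-free.
\end{itemize}
Now Lemma~\ref{round} gives an odd 1-cusped cover $M_2$ of $M_1$, with
a reduction which begins with the preimage of $S$ and has trivial guts
groups. Lemma~\ref{fibers} completes the proof of Claim~\ref{claim},
and so of the theorem.
\end{proof}

\end{document}
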